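# Renormalization without derivatives for the stochastic transport equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Attanasio and Flandoli proved that bounded weak solutions of $du+b\cdot\nabla u\,dt+\nabla u\circ dW=0$ are renormalized when $b\in L^1_tBV_{\rm loc}$, and deduced a uniqueness theorem. We show that no derivative of $b$ is needed, apart from the locally integrable divergence that gives the equation a meaning. If $b\in L^2_tL^2_{\rm loc}+L^1_tBV_{\rm loc}$, every bounded weak solution, in any filtration, is renormalized. Pathwise uniqueness is then equivalent to uniqueness for the advection–diffusion equation. In particular it holds for every divergence-free $b\in L^2_{t,x}$, a supercritical class. For such drifts the associated SDE has a strong solution from almost every point. The exponent $2$ is optimal.

## 1. Introduction

### 1.1 Setting

Let $Q=(0,T)\times\mathbb R^d$ and $Q_R=(0,T)\times B_R$. By $L^p_{\rm loc}$ we mean $L^p(Q_R)$ for every $R$. Let $b:Q\to\mathbb R^d$ be deterministic, with $b,\operatorname{div}b\in L^1_{\rm loc}$. A *basis* is a filtered probability space satisfying the usual conditions, together with a $d$-dimensional $(\mathcal F_t)$-Brownian motion $W$. We study
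$$du+b\cdot\nabla u\,dt+\nabla u\circ dW=0,\qquad u|_{t=0}=u_0, \tag{1}$$
where $u_0$ is bounded and $\mathcal F_0\otimes\mathcal B(\mathbb R^d)$-measurable.

Put $L^*\varphi=\operatorname{div}(b\varphi)+\frac12\Delta\varphi$. A **solution** is a bounded, progressively measurable random field $u$ such that, for each $\varphi\in C_c^\infty(\mathbb R^d)$ and a.e. $(\omega,t)$,
$$\langle u_t,\varphi\rangle=\langle u_0,\varphi\rangle+\int_0^t\langle u_s,L^*\varphi\rangle\,ds+\int_0^t\langle u_s,\nabla\varphi\rangle\cdot dW_s. \tag{2}$$
This is the Itô form of the weak $L^\infty$-solutions of [AF]. We also consider
$$\partial_tv+b\cdot\nabla v=\tfrac12\Delta v,\qquad v|_{t=0}=0. \tag{3}$$
A bounded $v$ solves (3) if $\int_Qv(\partial_t\varphi+L^*\varphi)=0$ for all $\varphi\in C_c^\infty([0,T)\times\mathbb R^d)$.

### 1.2 Previous results

**Weakly differentiable drifts.** Attanasio and Flandoli [AF] proved renormalization for $b\in L^1_tBV_{\rm loc}$, using the deterministic commutator estimates of DiPerna–Lions [DL] and Ambrosio [Am]. Their main theorem gives uniqueness if, in addition, $(1+|x|)^{-N}|Db|$ has finite mass on $Q$ for some $N>d$, and
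$$b=b'+b'',\qquad b'\in L^2_tL^\infty_x,\qquad \frac{|b''|}{1+|x|},\ \operatorname{div}b''\in L^1_tL^\infty_x.$$
They also give a variant under the Ladyzhenskaya–Prodi–Serrin (LPS) condition, that is, $L^q_tL^p_x$ with $2/q+d/p\le1$.

**Subcritical and critical drifts.** Flandoli, Gubinelli and Priola [FGP] proved uniqueness for bounded Hölder drifts with $\operatorname{div}b\in L^p(Q)$, $p>2$. Beck, Flandoli, Gubinelli and Maurelli [BFGM] proved path-by-path uniqueness when both $b$ and $\operatorname{div}b$ satisfy the LPS condition, up to a regular part and with smallness at the endpoint $p=d$. Punshon-Smith [PS] obtained uniqueness for the continuity equation by renormalization when $2/q+d/p<1$. Kinzebulatov, Semënov and Song [KSS] treat Sobolev solutions for drifts with a small form bound.

**Uniqueness in the Brownian filtration.** Maurelli [Ma] proved uniqueness among solutions adapted to $W$, by Wiener chaos. Fedrizzi, Neves and Olivera [FNO] reached $b\in L^2_{\rm loc}$ with bounded divergence and a growth condition, for solutions that are adapted to $W$ and regular in the mean; see also [NO]. For a general solution these methods determine only $\mathbb E[u\mid W]$. They give neither renormalization nor strong solutions of the characteristic SDE. The distinction is like that between uniqueness in law and pathwise uniqueness, which do differ for additive noise, as Hess-Childs and Rowan showed [HR].

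**The SDE.** For drifts without weak derivatives, strong solutions are known under subcritical and critical conditions; see Krylov–Röckner [KR], Röckner–Zhao [RZ], Krylov [Kr] and Luo–Zhao [LZ].

To my knowledge, renormalization, pathwise uniqueness and almost-everywhere strong solvability were all unknown for general divergence-free $b\in L^2(Q)$, $d\ge2$.

### 1.3 New results

Our local hypothesis is
$$b\in L^2_{\rm loc}+L^1(0,T;BV_{\rm loc}),\qquad \operatorname{div}b\in L^1_{\rm loc}. \tag{H}$$
Nothing is assumed about the divergences of the two summands separately.

**Theorem 1 (renormalization).** Assume (H). If $u,\tilde u$ are solutions on the same basis, then $u\tilde u$ is a solution with datum $u_0\tilde u_0$. For every locally bounded Borel function $\beta$, the field $\beta(u)$ is a solution with datum $\beta(u_0)$.

**Theorem 2 (characterization of uniqueness).** Assume (H). Solutions exist for every basis and datum, and the following are equivalent.

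- (a) For every basis and datum, the solution is unique.
- (b) On some basis, the only solution with $u_0=0$ is $u=0$.
- (c) The only bounded solution of (3) is $v=0$.

When these hold, the solution $u$ is strongly stable in the following sense. Let $b_n$ satisfy (H), with $b_n\to b$ and $\operatorname{div}b_n\to\operatorname{div}b$ in $L^1_{\rm loc}$. Let $u_n$ be uniformly bounded solutions with drift $b_n$ and datum $u_0$. Then $u_n\to u$ in $L^2(\Omega\times Q_R)$ for every $R$.

**Theorem 3 (explicit criterion).** Assume (H). Suppose there are $\delta\in[0,2]$ and nonnegative $\gamma\in L^1(0,T)$, $\kappa\in L^1(Q)$ such that, for a.e. $t$,
$$\int\phi^2\operatorname{div}b(t)\le\delta\int|\nabla\phi|^2+\gamma(t)\int\phi^2\quad\text{for all }\phi\in C_c^\infty(\mathbb R^d), \tag{D}$$
$$-\frac{x\cdot b(t,x)}{1+|x|^2}\le\gamma(t)+\kappa(t,x)\quad\text{for a.e. }x. \tag{G}$$
If $\delta=2$, suppose also that $\kappa$ vanishes outside some $Q_R$. Then (a)–(c) hold.

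**Corollary 4.** Properties (a)–(c) hold if $b$ satisfies (H) and $b=b'+b''$, where

- $b'\in L^q_tL^p_x$ with $2\le p\le\infty$, $p>d$ and $2/q+d/p\le1$;
- $|b''|/(1+|x|)\in L^1(Q)+L^1_tL^\infty_x$, and $\operatorname{div}b''\le\gamma(t)$ for some $\gamma\in L^1(0,T)$.

Corollary 4 contains the main theorem of [AF]. It also covers the following two classes, with no further hypothesis:

- every $b\in L^2_tL^\infty_x$ with $\operatorname{div}b\in L^1_{\rm loc}$;
- every $b\in L^2(Q)$ with $\operatorname{div}b\in L^1_tL^\infty_x$.

For the second class $2/q+d/p=1+d/2$, far outside the LPS range.

**Theorem 5 (strong solutions).** Let $b\in L^2(Q)$ be Borel, with $\operatorname{div}b\in L^1_tL^\infty_x$. For a.e. $x$, the equation
$$X_t=x+\int_0^tb(s,X_s)\,ds+W_t \tag{4}$$
has a strong solution with $\int_0^T|b(t,X_t)|^2dt<\infty$ a.s. Pathwise uniqueness holds among solutions with this property.

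**Theorem 6 (sharpness).**

1. For $d\ge2$ there is a divergence-free $b\in\bigcap_{p<2}L^p_tL^\infty_x$ for which (1) has a nonzero, non-renormalized solution with $u_0=0$.
2. For $d\ge3$ and every $\delta>2$, there is a drift satisfying (H), (D) and (G) with $\gamma=\kappa=0$ for which uniqueness fails.

In Theorem 5, "a.e. $x$" cannot be replaced by "every $x$". For $d\ge2$, Luo and Zhao [LZ] construct a divergence-free drift $t^{-1/2}B(x/\sqrt t)$, with $B\in C_c^\infty$, that admits no strong solution from the origin. This drift lies in $L^2(Q)$.

Our results on (1) concern pathwise uniqueness of bounded solutions. We do not claim the path-by-path uniqueness that [BFGM] obtain in the LPS class.

### 1.4 Method

In [AF] the noise is used only after renormalization. We use it to prove renormalization.

The correlation $\mathbb E[u(t,x)u(t,y)]$ solves a degenerate parabolic equation that diffuses only along simultaneous translations of $x$ and $y$. In the DiPerna–Lions commutator, the difference quotient can be moved from $b$ onto the correlation, and it then points in exactly this direction.

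The new ingredient is Proposition 10, a uniform $L^2$ bound on that difference quotient for an arbitrary bounded distributional solution. The energy estimate behind it loses one derivative of the averaging kernel but gains a square root, so it closes in a scale of Gevrey norms.

Several other ideas are borrowed. Deducing uniqueness from the equation for $\mathbb E\beta(u)$ is the idea of [AF]. Parabolic equations for moments are central to [BFGM], and two-point motions to [LR]. Further credits appear where they are used.

## 2. Preliminaries

We write $\|\cdot\|_p$ for the norm of $L^p(Q)$ and usually suppress $t$. Let $\eta(z)=c\exp(-1/(1-|z|^2))\mathbf 1_{|z|<1}$, with $\int\eta=1$, and let $\eta_\varepsilon=\varepsilon^{-d}\eta(\cdot/\varepsilon)$. We use the classical fact that $\eta$ is of Gevrey class 2:
$$\sup|\partial^\alpha\eta|\le C^{|\alpha|+1}(\alpha!)^2.$$

For a vector field $a\in L^1_tBV_x$, put $V(a)=\sum_i\int_0^T|Da^i(t)|(\mathbb R^d)\,dt$. Then
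$$\|a(\cdot+h)-a\|_1\le|h|\,V(a),\qquad\Big|\int_Qa\cdot\nabla\varphi\Big|\le V(a)\|\varphi\|_\infty. \tag{5}$$

**Lemma 7.** Assume (H), and let $\chi\in C_c^\infty(\mathbb R^d)$ and $\sigma>0$. Then $\chi b=b_1+b_2$, where both fields have compact support in $x$, $b_1\in L^2(Q)$, $b_2\in L^1_tBV_x$ and $V(b_2)<\sigma$.

*Proof.* By (H), $\chi b=a_1+a_2$ with compactly supported $a_1\in L^2(Q)$ and $a_2\in L^1_tBV_x$. Let $T_\lambda a_2$ be the componentwise truncation at the levels $\pm\lambda$. It belongs to $L^2(Q)$. By the coarea formula and dominated convergence,
$$V(a_2-T_\lambda a_2)=\sum_i\int_0^T\!\!\int_{|s|>\lambda}\operatorname{Per}\{a_2^i(t)>s\}\,ds\,dt\to0\qquad(\lambda\to\infty).$$
Take $b_2=a_2-T_\lambda a_2$ with $\lambda$ large. ∎

**Lemma 8.** Let $f\in L^\infty(Q)$ vanish for $x$ outside a ball $K$. Suppose that, in $\mathcal D'(Q)$,
$$\partial_tf+\operatorname{div}(af)-\tfrac12\Delta f=\operatorname{div}A+F,$$
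with $a\in L^1_tBV_x$, $A\in L^2(Q)$ and $F\in L^1(Q)$. Then
$$\|\nabla f\|_2^2\le C_d\Big[(|K|+V(a))\|f\|_\infty^2+\|A\|_2^2+\|f\|_\infty\|F\|_1\Big].$$

*Proof.* The function $f^r=\eta_r*f$ belongs to $W^{1,1}(0,T;L^2)$. Put $\mu_r=\eta_r*\eta_r$. Since $\nabla\mu_r$ is odd,
$$\begin{aligned}\frac12\frac d{dt}\int|f^r|^2+\frac12\int|\nabla f^r|^2={}&\frac12\iint f(x)f(y)\,(a(x)-a(y))\cdot\nabla\mu_r(x-y)\,dx\,dy\\&-\int(\eta_r*A)\cdot\nabla f^r+\int(\eta_r*F)f^r.\end{aligned}$$
By (5), the time integral of the right side is at most
$$C_d\|f\|_\infty^2V(a)+\|A\|_2^2+\tfrac14\|\nabla f^r\|_2^2+\|f\|_\infty\|F\|_1.$$
Also $\int|f^r(t)|^2\le|K|\|f\|_\infty^2$ for all $t$. Absorb the gradient term and let $r\to0$. ∎

**Lemma 9.** Let $b_n\to b$ and $\operatorname{div}b_n\to\operatorname{div}b$ in $L^1_{\rm loc}$. Let $u_n$ be uniformly bounded and progressively measurable. Suppose $u_n$ satisfies (2) with drift $b_n$ and datum $u_0$, up to an error that tends to $0$ in $L^2(\Omega\times(0,T))$ for each $\varphi$. Then a subsequence converges weakly-$*$, and every such limit is a solution with drift $b$ and datum $u_0$.

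*Proof.* Use weak compactness in the Hilbert space of progressively measurable fields that are square integrable with weight $e^{-|x|}$. By the uniform bound, the convergence is also weak-$*$. Replacing $b_n$ by $b$ in (2) adds an error that tends to $0$ uniformly. Every remaining term converges weakly in $L^2(\Omega\times(0,T))$. For the Itô integral this holds because it is a bounded linear operator of its integrand. ∎

## 3. The two-point estimate

On $\mathbb R^d_x\times\mathbb R^d_y$, write $\bar\nabla=\nabla_x+\nabla_y$ and $\bar\Delta=\bar\nabla\cdot\bar\nabla$. Consider a bounded distributional solution $G(t,x,y)$ of
$$\partial_tG+\operatorname{div}_x(b(x)G)+\operatorname{div}_y(b(y)G)-\tfrac12\bar\Delta G=\bar\nabla\cdot J+S. \tag{6}$$

A *kernel* is a smooth function on $\mathbb R^d$ supported in $\overline{B_1}$. For a kernel $\psi$, a vector field $a$ and $0<\varepsilon\le1$, define
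$$f_\psi(x)=\int\psi(z)\,G(x,x+\varepsilon z)\,dz,\qquad\tilde f_\psi(x)=\int\psi(z)\,G(x-\varepsilon z,x)\,dz,$$
$$H_\psi=\frac1\varepsilon\big(\tilde f_{\partial_i\psi}-f_{\partial_i\psi}\big)_{i=1}^d,$$
$$\mathcal R_\psi[a](x)=\int\frac{a(x+\varepsilon z)-a(x)}\varepsilon\cdot\nabla\psi(z)\,G(x,x+\varepsilon z)\,dz.$$
Define $J_\psi$ and $S_\psi$ from $J$ and $S$ in the same way as $f_\psi$ from $G$. All these objects depend on $\varepsilon$.

Test (6) with $\varphi(t,x)\,\varepsilon^{-d}\psi((y-x)/\varepsilon)$. Since $\bar\nabla$ annihilates functions of $y-x$, we get
$$\partial_tf_\psi+\operatorname{div}(bf_\psi)-\tfrac12\Delta f_\psi=\operatorname{div}J_\psi+S_\psi+\mathcal R_\psi[b]. \tag{7}$$
Substituting $x\mapsto x-\varepsilon z$ in the term containing $a(x+\varepsilon z)$ gives
$$\begin{aligned}\int_Q\mathcal R_\psi[a]\,\varphi={}&\int_Q\varphi\,a\cdot H_\psi\\&+\int_Q\!\int a(x)\cdot\nabla\psi(z)\,G(x-\varepsilon z,x)\,\frac{\varphi(x-\varepsilon z)-\varphi(x)}\varepsilon\,dz.\end{aligned} \tag{8}$$
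Finally, by (5),
$$\|\mathcal R_\psi[a]\|_1\le\|G\|_{L^\infty}\|\nabla\psi\|_{L^1}V(a). \tag{9}$$

**Proposition 10.** Let $b=b_1+b_2$ with $b_1\in L^2(Q)$ and $b_2\in L^1_tBV_x$. Let $G,J,S$ satisfy (6) and vanish unless $x$ and $y$ both lie in a fixed ball $K$. Assume that $G$ is bounded and that
$$|J|\le j(t),\qquad|S|\le s(t,x)+s(t,y),\qquad j\in L^2(0,T),\quad s\in L^1(Q).$$
Then
$$\sup_{0<\varepsilon\le1}\big(\|\nabla f_\eta\|_2+\|H_\eta\|_2\big)<\infty.$$

*Proof.* For integers $m\ge0$ and smooth $\psi$, set
$$[\psi]_m=\sum_{\alpha\in\mathbb N_0^d}\frac{2^{-m|\alpha|}}{(\alpha!)^3}\sup_{B_1}|\partial^\alpha\psi|.$$
These norms dominate $\sup_{B_1}|\psi|$ and satisfy
$$[\eta]_m\le[\eta]_0<\infty,\qquad[\psi_1\psi_2]_m\le[\psi_1]_m[\psi_2]_m,\qquad[\partial_i\psi]_{m+1}\le8\cdot2^m[\psi]_m. \tag{10}$$
The first property follows from the Gevrey bound, and the second from Leibniz' rule. The third follows by shifting the index $\alpha$, since $(n+1)^32^{-n}\le8$ for all integers $n\ge0$.

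Fix $\varepsilon$ and define
$$N_m=\sup\big\{\|\nabla f_\psi\|_2+\|\nabla\tilde f_\psi\|_2:\ \psi\text{ a kernel},\ [\psi]_m\le1\big\}\in[0,\infty].$$
Below, $C$ may depend on $d,T,K,\|G\|_{L^\infty},j,s,b_1,b_2$. It never depends on $\varepsilon$, $m$ or $\psi$.

**Step 1: energy estimate.** Let $\psi$ be a kernel with $[\psi]_m\le1$. Then $|\psi|\le1$ and $|\nabla\psi|\le C2^m$. Hence
$$\|f_\psi\|_\infty+\|J_\psi\|_2+\|S_\psi\|_1\le C,\qquad\|\mathcal R_\psi[b_2]\|_1\le C2^m.$$
For $a=b_1$, the last term of (8) is bounded by $C2^m\|\nabla\varphi\|_2$. By the Riesz representation theorem,
$$\mathcal R_\psi[b_1]=b_1\cdot H_\psi+\operatorname{div}A',\qquad\|A'\|_2\le C2^m.$$
Apply Lemma 8 to (7), with
$$a=b_2,\qquad A=J_\psi+A'-b_1f_\psi,\qquad F=S_\psi+\mathcal R_\psi[b_2]+b_1\cdot H_\psi.$$
This gives $\|\nabla f_\psi\|_2^2\le C(4^m+\|H_\psi\|_2)$.

Now exchange $x$ and $y$ in $G,J,S$, and replace $\psi(z)$ by $\psi(-z)$. This preserves the hypotheses, exchanges $f_\psi$ with $\tilde f_\psi$, and leaves $H_\psi$ unchanged. Therefore
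$$\|\nabla f_\psi\|_2^2+\|\nabla\tilde f_\psi\|_2^2\le C\big(4^m+\|H_\psi\|_2\big). \tag{11}$$
The definition of $H_\psi$ gives the crude bound $\|H_\psi\|_2\le C2^m/\varepsilon$. Consequently
$$N_*:=\sup_{m\ge0}2^{-m}N_m\le C\varepsilon^{-1/2}<\infty. \tag{12}$$

**Step 2: comparison of the two averages.** We claim that, for every $m$ and every kernel $\psi$ with $[\psi]_m<\infty$,
$$\|\tilde f_\psi-f_\psi\|_2\le C\varepsilon\,[\psi]_mN_m. \tag{13}$$
First, $\|f_\psi-\eta_\varepsilon*f_\psi\|_2\le\varepsilon\|\nabla f_\psi\|_2\le\varepsilon[\psi]_mN_m$, and the same holds for $\tilde f_\psi$. It remains to estimate
$$\eta_\varepsilon*(\tilde f_\psi-f_\psi)(x)=\iint\big[\eta_\varepsilon(x-x'-\varepsilon z)-\eta_\varepsilon(x-x')\big]\psi(z)\,G(x',x'+\varepsilon z)\,dz\,dx'.$$
The bracket equals $-\varepsilon\sum_iz_i\,\partial_{x_i}\int_0^1\eta_\varepsilon(x-x'-\theta\varepsilon z)\,d\theta$. Take the derivative outside the integral and then substitute $x'=x-\varepsilon w$. This gives
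$$\eta_\varepsilon*(\tilde f_\psi-f_\psi)(x)=-\varepsilon\sum_i\partial_{x_i}\int_{|w|\le2}f_{\psi_{i,w}}(x-\varepsilon w)\,dw,$$
where
$$\psi_{i,w}(z)=z_i\,\psi(z)\int_0^1\eta(w-\theta z)\,d\theta.$$
Each $\psi_{i,w}$ is a kernel. Since $[z_i]_m\le2$ and $[\eta(w-\theta\,\cdot)]_m\le[\eta]_0$, (10) gives $[\psi_{i,w}]_m\le2[\eta]_0[\psi]_m$. Hence $\|\nabla f_{\psi_{i,w}}\|_2\le C[\psi]_mN_m$, and Minkowski's inequality proves (13).

**Step 3: closing the estimate.** Apply (13) to $\partial_i\psi$ at level $m+1$, and use (10):
$$\|H_\psi\|_2\le C2^m[\psi]_mN_{m+1}\le C4^m[\psi]_mN_*. \tag{14}$$
Inserting this in (11) gives $N_m^2\le C4^m(1+N_*)$ for every $m$. Thus
$$N_*^2\le C(1+N_*).$$
Since $N_*$ is finite by (12), it is bounded independently of $\varepsilon$. The definition of $N_0$ and (14), with $\psi=\eta$ and $m=0$, finish the proof. ∎

## 4. Proof of Theorem 1

**Step 1: the correlation equation.** Fix a bounded random variable $\xi$. By the Itô isometry and the Riesz representation theorem, there is a progressively measurable $h\in L^2(\Omega\times(0,T);\mathbb R^d)$ such that
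$$\mathbb E\Big[\xi\int_0^TY_t\cdot dW_t\Big]=\mathbb E\int_0^Th_t\cdot Y_t\,dt \tag{15}$$
for every progressively measurable, square integrable $Y$. This holds in any filtration. Define
$$G=\mathbb E[\xi\,u_t(x)\tilde u_t(y)],\qquad J=-\mathbb E[h_t\,u_t(x)\tilde u_t(y)],\qquad S=\big(\operatorname{div}b(x)+\operatorname{div}b(y)\big)G.$$

Apply Itô's product rule to $\ell(t)\langle u_t,\varphi_1\rangle\langle\tilde u_t,\varphi_2\rangle$, where $\ell\in C_c^\infty([0,T))$, using the continuous versions given by (2). The covariation contributes the mixed term in
$$\tfrac12\Delta_x+\tfrac12\Delta_y+\nabla_x\cdot\nabla_y=\tfrac12\bar\Delta.$$
Multiply by $\xi$, take expectations and use (15). Product test functions span a dense subspace of the test functions, so $G$ solves (6) with initial value $G_0=\mathbb E[\xi u_0(x)\tilde u_0(y)]$.

Fix $\varphi\in C_c^\infty([0,T)\times B_R)$. As in (7),
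$$\int_Q\Big[f_\eta\big(\partial_t\varphi+b\cdot\nabla\varphi+\tfrac12\Delta\varphi\big)-J_\eta\cdot\nabla\varphi+\big(S_\eta+\mathcal R_\eta[b]\big)\varphi\Big]+\int f_\eta^0\,\varphi(0)=0, \tag{16}$$
where $f_\eta^0$ is formed from $G_0$.

Put $g=\mathbb E[\xi u\tilde u]$. By continuity of translations and dominated convergence, for each $z$ both $G(x,x+\varepsilon z)$ and $G(x-\varepsilon z,x)$ converge to $g(x)$ as $\varepsilon\to0$, boundedly and in $L^1_{\rm loc}$. In the same way,
$$f_\eta\to g,\qquad f_\eta^0\to\mathbb E[\xi u_0\tilde u_0],\qquad J_\eta\to-\mathbb E[hu\tilde u],\qquad S_\eta\to2g\operatorname{div}b \tag{17}$$
locally in $L^1$. We shall prove that
$$\int_Q\mathcal R_\eta[b]\,\varphi\to-\int_Qg\varphi\operatorname{div}b. \tag{18}$$

**Step 2: localization.** Take $\chi\in C_c^\infty(\mathbb R^d)$ equal to $1$ on $B_{R+1}$, and let $\zeta=\chi(x)\chi(y)$. Then $\zeta G$ solves (6) with $J$ and $S$ replaced by
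$$\zeta J-G\bar\nabla\zeta\qquad\text{and}\qquad\zeta S-J\cdot\bar\nabla\zeta+G\big(b(x)\cdot\nabla_x\zeta+b(y)\cdot\nabla_y\zeta+\tfrac12\bar\Delta\zeta\big).$$
In this equation we may multiply $b$ by a cutoff equal to $1$ near $\operatorname{supp}\chi$. The hypotheses of Proposition 10 then hold, with
$$j=C(1+\mathbb E|h_t|),\qquad s=C\mathbf 1_K\big(j+|b|+|\operatorname{div}b|\big).$$
Neither side of (18) is changed by this localization. In Step 3, the letters $G$, $b$, $g$ denote the localized objects.

**Step 3: the commutator.** By Proposition 10, $\nabla g\in L^2(Q)$ and $H_\eta$ is bounded in $L^2(Q)$. Recall that $\int z_l\,\partial_i\eta\,dz=-\delta_{il}$. For any test function $\Theta$,
$$\int_QH_\eta\Theta=\int_Q\!\int\nabla\eta(z)\,G(x,x+\varepsilon z)\,\frac{\Theta(x+\varepsilon z)-\Theta(x)}\varepsilon\,dz\to-\int_Qg\nabla\Theta.$$
Hence $H_\eta\rightharpoonup\nabla g$ weakly in $L^2(Q)$.

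Given $\sigma>0$, split $b=b_1+b_2$ as in Lemma 7. By (8),
$$\int_Q\mathcal R_\eta[b_1]\,\varphi\to\int_Q\varphi\,b_1\cdot\nabla g+\int_Qg\,b_1\cdot\nabla\varphi=\int_Qb_1\cdot\nabla(g\varphi).$$
For $\Theta=\eta_r*(g\varphi)$, (5) gives
$$\Big|\int_Qb_1\cdot\nabla\Theta+\int_Q\Theta\operatorname{div}b\Big|=\Big|\int_Qb_2\cdot\nabla\Theta\Big|\le\sigma\|g\varphi\|_\infty.$$
As $r\to0$, we have $\nabla\Theta\to\nabla(g\varphi)$ in $L^2$, and $\Theta\to g\varphi$ boundedly a.e. So the bound on the leftmost expression also holds for $\Theta=g\varphi$. Using (9) for $b_2$, we conclude that
$$\limsup_{\varepsilon\to0}\Big|\int_Q\mathcal R_\eta[b]\,\varphi+\int_Qg\varphi\operatorname{div}b\Big|\le\sigma\big(1+\|\nabla\eta\|_{L^1}\big)\|G\|_{L^\infty}\|\varphi\|_\infty.$$
Since $\sigma$ is arbitrary, (18) follows.

**Step 4: conclusion.** Put $w=u\tilde u$. By (15), (17) and (18), the limit of (16) says that $\mathbb E[\xi Z]=0$, where
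$$Z=\langle u_0\tilde u_0,\varphi(0)\rangle+\int_0^T\langle w_t,\partial_t\varphi+L^*\varphi\rangle\,dt+\int_0^T\langle w_t,\nabla\varphi\rangle\cdot dW_t.$$
Since $\xi$ is arbitrary, $Z=0$ a.s.

Take $\varphi=\ell(t)\varphi_1(x)$ and integrate by parts in time. Then $Z$ is the integral of $\ell'$ against the difference of the two sides of (2), written for $w$ and $\varphi_1$. Letting $\ell'$ run through a countable dense subset of $L^2(0,T)$ shows that $w$ is a solution.

Constants are solutions, so the assertion about $\beta(u)$ holds for polynomials. On a compact interval containing the ranges of $u$ and $u_0$, the class of admissible $\beta$ is closed under bounded pointwise limits, by dominated convergence in (2). It therefore contains all bounded Borel functions on that interval. ∎

## 5. Proof of Theorem 2

The next lemma extends to (H) an argument known for $L^2$ drifts [LL, BCC].

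**Lemma 11.** Assume (H). Let $v$ be a bounded solution of (3), and put $v_\varepsilon=\eta_\varepsilon*v$. Then $v_\varepsilon\in W^{1,1}(0,T;C^k(\overline{B_R}))$ for all $k$ and $R$, $v_\varepsilon(0)=0$, and
$$r_\varepsilon:=\partial_tv_\varepsilon+b\cdot\nabla v_\varepsilon-\tfrac12\Delta v_\varepsilon\to0\quad\text{in }L^1_{\rm loc}.$$

*Proof.* For a cutoff $\chi$, the function $f=\chi v$ satisfies
$$\partial_tf+\operatorname{div}(bf)-\tfrac12\Delta f=-\operatorname{div}(v\nabla\chi)+vL^*\chi.$$
Lemmas 7 and 8 give $\nabla v\in L^2_{\rm loc}$.

Testing (3) with $\eta_\varepsilon(x-\cdot)$ gives the first two assertions, and also
$$r_\varepsilon(x)=\int v(y)\operatorname{div}_y\big[(b(y)-b(x))\,\eta_\varepsilon(y-x)\big]\,dy.$$
The divergence has integral zero, so we may subtract $v(x)$ from $v(y)$:
$$r_\varepsilon(x)=\int\big(v(x+\varepsilon z)-v(x)\big)\Big[\frac{b(x+\varepsilon z)-b(x)}\varepsilon\cdot\nabla\eta(z)+\eta(z)\operatorname{div}b(x+\varepsilon z)\Big]dz.$$

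On $Q_{R+1}$, split $b=b_1+b_2$ by Lemma 7. We estimate the three contributions in $L^1(Q_R)$.

- The contribution of $b_1$ is at most $C\|\nabla v\|_{L^2(Q_{R+1})}\sup_{|h|\le\varepsilon}\|b_1(\cdot+h)-b_1\|_2$, which tends to $0$.
- The contribution of $b_2$ is at most $C\|v\|_\infty\sigma$, by (5).
- The contribution of $\operatorname{div}b$ tends to $0$, by continuity of translations and boundedness of $v$.

Since $\sigma$ is arbitrary, the lemma follows. ∎

**Existence.** By mollification and cutoff, choose $b_n\in C_c^\infty([0,T]\times\mathbb R^d)$ with
$$\|b_n-b\|_{L^1(Q_n)}+\|\operatorname{div}(b_n-b)\|_{L^1(Q_n)}\le n^{-2}. \tag{19}$$
Let $X^n_t$ be the flow of diffeomorphisms of (4) with drift $b_n$. Itô's formula for $\varphi(X_t^n)\det DX_t^n$ shows that $u_0\circ(X_t^n)^{-1}$ is a solution with drift $b_n$. Now apply Lemma 9.

**(a)⇒(b)** is trivial.

**(c)⇒(a).** Let $u$ be the difference of two solutions with the same datum. By Theorem 1, $u^2$ is a solution with datum $0$. Hence $\mathbb Eu^2$ is a bounded solution of (3), and so it vanishes.

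**(b)⇒(c).** Let $v$ solve (3), with $|v|\le M$. On any given basis we construct a solution $u$ with $u_0=0$ and $\mathbb Eu=v$.

Take $b_n$ as in (19). Since $|\nabla v_{1/n}|\le Cn$, Lemma 11 gives
$$\big(\partial_t+b_n\cdot\nabla-\tfrac12\Delta\big)v_{1/n}\to0\quad\text{in }L^1_{\rm loc}.$$
Cut $v_{1/n}$ off outside $B_n$, extend it by zero to $t<0$, and mollify in time with a sufficiently narrow kernel supported in $(0,\infty)$. This produces $w_n\in C_c^\infty([0,T]\times\mathbb R^d)$ with $|w_n|\le M$ and $w_n(0)=0$, such that
$$w_n\to v,\qquad\rho_n:=\big(\partial_t+b_n\cdot\nabla-\tfrac12\Delta\big)w_n\to0\qquad\text{in }L^1_{\rm loc}.$$

Put $\lambda_n=(\rho_n^2+n^{-2})^{1/2}$. Solve, along the characteristics $X^n$,
$$du_n+b_n\cdot\nabla u_n\,dt+\nabla u_n\circ dW=\lambda_n\Big(w_n+\frac{\rho_n}{\lambda_n}-u_n\Big)dt,\qquad u_n(0)=0.$$
Along each characteristic this is a linear ODE relaxing towards a value in $[-M-1,M+1]$. Hence $|u_n|\le M+1$. The source term is therefore bounded by $(2M+2)\lambda_n$, which tends to $0$ in $L^1_{\rm loc}$.

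For fixed $n$, the spatial derivatives of $u_n$ are bounded uniformly in $\omega$, because the coefficients are smooth and the noise is additive. Taking expectations in the Itô form, we find that $e_n=\mathbb Eu_n-w_n$ is a bounded classical solution of
$$\partial_te_n+b_n\cdot\nabla e_n-\tfrac12\Delta e_n+\lambda_ne_n=0,\qquad e_n(0)=0.$$
By the maximum principle, $\mathbb Eu_n=w_n$. Lemma 9 now gives a solution $u$ with $u_0=0$ and $\mathbb Eu=v$. Thus (b) forces $v=0$.

**Stability.** Let $b_n,u_n$ be as in the statement of the theorem. Lemma 9 and uniqueness give $u_n\rightharpoonup u$ weakly-$*$. By Theorem 1, $u_n^2$ and $u^2$ are solutions with datum $u_0^2$, so likewise $u_n^2\rightharpoonup u^2$. Expanding the square gives $\mathbb E\int_{Q_R}|u_n-u|^2\to0$. ∎

## 6. Proofs of Theorem 3 and Corollary 4

We verify (c). The use of high powers below the critical form bound, and of exponentials at it, follows the theory of form-bounded drifts; see Kinzebulatov [Ki].

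Let $v$ be a bounded solution of (3). Let $\beta$ be smooth, with
$$(\beta')^2+\beta\beta''\ge\delta(\beta')^2. \tag{20}$$
With $v_\varepsilon,r_\varepsilon$ as in Lemma 11, the function $w=\beta(v_\varepsilon)$ satisfies
$$\big(\partial_t+b\cdot\nabla-\tfrac12\Delta\big)w^2\le2(\beta\beta')(v_\varepsilon)\,r_\varepsilon-\delta|\nabla w|^2.$$
Multiply by $\phi^2$, where $\phi\in C_c^\infty(\mathbb R^d)$, and integrate by parts. Apply (D) to $w\phi$, using the identity
$$\int|\nabla(w\phi)|^2=\int\phi^2|\nabla w|^2-\int w^2\phi\Delta\phi.$$
The terms containing $\nabla w$ cancel. Letting $\varepsilon\to0$, we get for a.e. $t$
$$\int\beta(v_t)^2\phi^2\le\beta(0)^2\!\int\phi^2+\int_0^t\!\!\int\beta(v)^2\Big(\gamma\phi^2+b\cdot\nabla(\phi^2)+\tfrac12\Delta(\phi^2)-\delta\phi\Delta\phi\Big). \tag{21}$$

Choose smooth, radial, nonincreasing functions $\vartheta$ and $\chi$, both equal to $1$ on $B_1$, with $\vartheta=|x|^{-d}$ for $|x|\ge2$ and $\chi$ compactly supported. For $R'\ge R\ge1$, put $\vartheta_R=\vartheta(\cdot/R)$ and $\phi=\vartheta_R\,\chi(\cdot/R')$. Then $\nabla(\phi^2)=-\nu(x)x$, where, uniformly in $R$ and $R'$,
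$$0\le\nu\le\frac{C\vartheta_R^2\,\mathbf 1_{|x|\ge R}}{1+|x|^2},\qquad|\Delta(\phi^2)|+|\phi\Delta\phi|\le C\vartheta_R^2.$$
By (G), the bracket in (21) is at most $C(1+\gamma)\vartheta_R^2+C\kappa\mathbf 1_{|x|\ge R}$. Let $R'\to\infty$ and apply Gronwall's lemma:
$$\int\beta(v_t)^2\vartheta_R^2\le C\Big(\beta(0)^2\int\vartheta_R^2+\|\beta(v)\|_\infty^2\int_0^T\!\!\int_{|x|\ge R}\kappa\Big). \tag{22}$$
The constant is independent of $\beta$ and $R$.

If $\delta<2$, take $\beta(s)=s^n$ with an integer $n\ge2$ such that $2-1/n\ge\delta$. Then (20) holds, and letting $R\to\infty$ in (22) gives $v=0$.

If $\delta=2$, fix $R$ so large that the last term of (22) vanishes. The function $\beta(s)=e^{\lambda s}$ satisfies (20). Thus $\int_Qe^{2\lambda v}\vartheta_R^2$ is bounded uniformly in $\lambda\in\mathbb R$. Letting $\lambda\to\pm\infty$ gives $v=0$. This proves Theorem 3. ∎

*Proof of Corollary 4.* Put $\theta=d/p<1$. The Hölder, Gagliardo–Nirenberg and Young inequalities give
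$$\begin{aligned}2\Big|\int\phi\,b'\cdot\nabla\phi\Big|&\le C\|b'(t)\|_{L^p}\|\nabla\phi\|_{L^2}^{1+\theta}\|\phi\|_{L^2}^{1-\theta}\\&\le\|\nabla\phi\|_{L^2}^2+C\|b'(t)\|_{L^p}^{2/(1-\theta)}\|\phi\|_{L^2}^2.\end{aligned}$$
Since $2/(1-\theta)\le q$, condition (D) holds with $\delta=1$. Splitting $b'(t)$ at height $\|b'(t)\|_{L^p}$ shows that $b'\in L^1(Q)+L^1_tL^\infty_x$. Hence (G) holds. ∎

## 7. Proof of Theorem 5

We may assume that $W$ is defined on $[0,\infty)$. Extend $b$ by zero in time, and let $b_n$ be its space-time mollifications, with flows $X^n$. Put $\Lambda=\exp\|\operatorname{div}b\|_{L^1_tL^\infty_x}$. Liouville's formula gives
$$\mathbb E\int|f(X_t^n(x))|^2dx\le\Lambda\int|f|^2. \tag{23}$$

*Claim.* For each $t$, $R$ and $f\in L^2(\mathbb R^d)$, the sequence $f(X_t^n)$ is Cauchy in $L^2(\Omega\times B_R)$.

By (23), we may assume that $f$ is bounded. We reverse time. For $s\le t$, set
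$$\hat W_s=W_{t-s}-W_t,\qquad\hat b_n(s)=-b_n(t-s).$$
For $t<s\le t+1$, set $\hat W_s=\hat W_t+W_s-W_t$ and $\hat b_n(s)=0$. Then $\hat W$ is a Brownian motion in its own augmented filtration.

The flow of $(\hat b_n,\hat W)$ at time $t$ is $(X_t^n)^{-1}$. So the corresponding solution of (1) with datum $f$ satisfies
$$u_n(s,x)=f\big(X_t^n(x-W_s+W_t)\big),\qquad t\le s\le t+1.$$
The limiting drift $\hat b$ satisfies the hypotheses of Corollary 4, because $|\hat b|\le|\hat b|^2+1$. By the stability part of Theorem 2, $u_n$ is Cauchy in $L^2(\Omega\times(t,t+1)\times B_{R+1})$. The event $\{|W_s-W_t|\le1\}$ is independent of all the maps $X_t^n$, and its probability is bounded below for $s\in[t,t+1]$. Restricting to this event proves the claim.

By the claim, (23) and dominated convergence in $t$, the sequence $b_n(t,X_t^n)$ is Cauchy in $L^2(\Omega\times Q_R)$. Hence $X^n$ converges in $L^2(\Omega\times B_R;C([0,T];\mathbb R^d))$, for every $R$, to some $X$ adapted to $W$.

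By Fatou's lemma, $X$ satisfies (23) for $f\in C_c$, and hence for all Borel $f$. Approximating $b$ in $L^2(Q)$ by functions in $C_c(Q)$ now shows that $b_n(t,X_t^n)\to b(t,X_t)$ in $L^2(\Omega\times Q_R)$. Thus $X(x)$ is a strong solution of (4) for a.e. $x$, and
$$\int\mathbb E\int_0^T|b(t,X_t(x))|^2\,dt\,dx\le\Lambda\|b\|_2^2.$$

For uniqueness we use a consequence of Girsanov's theorem [KS, Proposition 5.3.10]: any two weak solutions of (4) with $\int_0^T|b(t,X_t)|^2dt<\infty$ a.s. have the same joint law of $(X,W)$. The solution just constructed has the form $X=\Psi_x(W)$, with $\Psi_x$ measurable. So every solution $(X',W')$ in this class satisfies $X'=\Psi_x(W')$ a.s. This last step is the standard dual Yamada–Watanabe argument. ∎

## 8. Proof of Theorem 6

### 8.1 The exponent 2

We use Depauw's mechanism of unmixing from infinitely small scales [De], run too fast for the noise to interfere. Moerschell and Sorella [MS] used such an acceleration for the advection–diffusion equation. It suffices to treat $d=2$, since one can add variables on which nothing depends.

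Let $k_n=2^ne_1$ for even $n$ and $k_n=2^ne_2$ for odd $n$. Set
$$q_n=k_{n+1}-k_n,\qquad a_n=\frac{k_n}{|k_n|^2}+\frac{k_{n+1}}{|k_{n+1}|^2},\qquad\tau_n=4^{-n}n^{-4},\qquad t_n=\sum_{l\ge n}\tau_l.$$
Then $a_n\cdot q_n=0$, $a_n\cdot k_n=1$ and $|a_n|\le2^{1-n}$.

Fix a large $n_0$ with $t_{n_0}<T$, and let $\{\cdot\}$ denote the fractional part. Define
$$b(t,x)=\tau_n^{-1}a_n\{q_n\cdot x\}\qquad\text{for }t_{n+1}<t\le t_n,\ n\ge n_0,$$
and $b=0$ for $t>t_{n_0}$. This field is divergence-free and $\mathbb Z^2$-periodic. For $1\le p<2$,
$$\int_0^T\|b(t)\|_{L^\infty}^p\,dt\le C\sum_n2^{n(p-2)}n^{4(p-1)}<\infty.$$

For $s=t_{n+1}\le t\le t_n$, the stochastic flow is explicit:
$$X_{s,t}(x)=x+W_t-W_s+\frac{a_n}{\tau_n}\int_s^t\{q_n\cdot(x+W_r-W_s)\}\,dr.$$
It is a shear followed by a translation, so it is a measure-preserving bijection of $\mathbb R^2$ and of $\mathbb T^2$. Composition defines $X_{t_N,t}$ for all $t\ge t_N$.

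Modulo integers, $k_n\cdot X_{s,t_n}(x)-k_{n+1}\cdot x$ equals
$$k_n\cdot(W_{t_n}-W_s)+\frac1{\tau_n}\int_s^{t_n}\big(\{q_n\cdot(x+W_r-W_s)\}-\{q_n\cdot x\}\big)\,dr.$$
Put $c_n(x)=\cos(2\pi k_n\cdot x)$. Since $\int_0^1|\{y+h\}-\{y\}|\,dy\le2|h|$, we obtain
$$\mathbb E\|c_n\circ X_{t_{n+1},t_n}-c_{n+1}\|_{L^1(\mathbb T^2)}\le C2^n\sqrt{\tau_n}=Cn^{-2}. \tag{24}$$

For $N>n_0$, let $u_t^N=c_N\circ X_{t_N,t}^{-1}$ for $t\ge t_N$, and $u_t^N=0$ for $t<t_N$. By Itô's formula, $u^N$ satisfies (2) with datum $0$, up to the error $\mathbf 1_{t\ge t_N}\langle c_N,\varphi\rangle$. This error tends to $0$. By Lemma 9, a subsequence converges weakly-$*$ to a periodic solution $u$ with $u_0=0$.

Summing (24) and using measure preservation gives
$$\mathbb E\|u^N_{t_{n_0}}-c_{n_0}\|_{L^1(\mathbb T^2)}\le C\sum_{n\ge n_0}n^{-2}\le\tfrac14,$$
provided $n_0$ is large. After time $t_{n_0}$ the flow is a translation. Hence, for $t>t_{n_0}$,
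$$\mathbb E\int_{\mathbb T^2}u_t^N(x)\,c_{n_0}(x-W_t+W_{t_{n_0}})\,dx\ge\tfrac12-\tfrac14.$$
Integrated in $t$, this inequality passes to the limit, so $u\ne0$.

Suppose $u^2$ were a solution with datum $0$. Testing (2) with a function whose integer translates sum to $1$ would give $\int_{\mathbb T^2}u_t^2=0$, a contradiction. So $u$ is not renormalized.

### 8.2 The constant 2

We use the classical Hardy drift; compare the examples in [BFGM]. Let $d\ge3$, $\delta>2$, $c=\delta(d-2)/4$ and $b=cx/|x|^2$. Then $b\in L^2_{\rm loc}$, $x\cdot b\ge0$, and
$$\operatorname{div}b=\delta\,\frac{(d-2)^2}{4|x|^2}\in L^1_{\rm loc}.$$
So (H) and (G) hold, and (D) with $\gamma=0$ is Hardy's inequality.

Put $a=2c-d+2$, which is positive because $\delta>2$. Define
$$v(t,x)=F\big(|x|/\sqrt t\big),\qquad F(s)=\int_s^\infty r^{a-1}e^{-r^2/2}\,dr.$$
The function $v$ is bounded and nonzero, and it tends to $0$ as $t\downarrow0$ for $x\ne0$. Since $F''=\big(\frac{a-1}s-s\big)F'$, it solves (3) classically away from $x=0$.

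Cutting a test function off in $B_r$ changes the weak formulation by $O(r^{d-2})$, which tends to $0$ with $r$. So $v$ solves (3) on all of $\mathbb R^d$. By Theorem 2, uniqueness for (1) fails on every basis. ∎
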